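\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\pr}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Cs}{C^\infty_{c,\sigma}}
\newcommand{\Hp}[1]{$(\mathrm H_{#1})$}
\newcommand{\Sp}[1]{$(\mathrm S_{#1})$}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Stokes operator on non-Lipschitz domains]{The Helmholtz projection and the Stokes operator on non-Lipschitz domains}
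\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop an $L^p$-theory for the no-slip Stokes operator on inner uniform domains in $\R^d$. These domains may be unbounded and may have cracks or fractal boundary, and the viscosity is only assumed to be bounded and measurable. For $|1/p-1/2|\le 1/d$ we show that the resolvent estimate holds in $L^p$ if and only if the Helmholtz projection is bounded on $L^p$, and that it then comes with maximal regularity and a bounded $H^\infty$-calculus. This is always the case for $p$ near $2$. We also construct a bounded John domain on which the Helmholtz decomposition exists for every $p\in(1,\infty)$, while the Stokes semigroup acts on $L^p_\sigma$ only for $p=2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the following equivalence. Let $\Omega\subsetneq\R^d$, $d\ge2$, be an inner uniform domain with Helmholtz projection $P$. Let $A=-P\dv\mu\nabla$ be the Stokes operator with no-slip boundary condition, where $\mu$ is bounded, measurable and elliptic. If $p\in(1,\infty)$ and $|1/p-1/2|\le1/d$, then
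\[
\|P\|_{L^p\to L^p}<\infty
\quad\Longleftrightarrow\quad
\sup_{\lambda>0}\|\lambda(\lambda+A)^{-1}P\|_{L^p\to L^p}<\infty ,
\]
and in that case $A$ has a bounded $H^\infty$-calculus and maximal regularity on $L^p_\sigma(\Omega)$, see Theorem~\ref{thm:main}. Both conditions hold for all $p$ in an interval around $2$ which depends only on $d$ and the uniformity constant. Inner uniform domains include Lipschitz domains, the von Koch snowflake and the slit disc. For John domains, where narrow passages are allowed, the implication from left to right fails for every $p\ne2$, already when $\mu=I$, see Theorem~\ref{thm:counter}.

The question whether the Helmholtz decomposition suffices for an $L^p$-theory of the Stokes operator has been studied for increasingly rough boundaries; see the introduction of \cite{GT}. For smooth bounded domains the theory is classical \cite{Giga}. Geissert, Heck, Hieber and Sawada \cite{GHHS} gave a positive answer for unbounded domains of uniform class $C^3$. For bounded Lipschitz domains in $\R^3$ a positive answer was conjectured by Taylor \cite{Taylor} and proved by Shen \cite{Shen12}, whose result covers $|1/p-1/2|<1/(2d)+\eps$ for $d\ge3$. Kunstmann and Weis \cite{KW} added the $H^\infty$-calculus, and Gabel and Tolksdorf \cite{GT} treated $d=2$. Recent work concerns $C^1$-domains \cite{GS1,GS2,Liang}, boundaries in multiplier classes \cite{BG}, and solenoidal data with large $p$ on three-dimensional Lipschitz domains \cite{Shen26}. The last paper also contains the easy implication from right to left for Lipschitz domains. Measurable coefficients were treated on $\R^d$ by Tolksdorf \cite{Tolk} and Haardt \cite{Haardt}. The results on domains rest on flattening the boundary or on Rellich identities and layer potentials. To our knowledge, no resolvent estimate for $p\neq2$ was known on domains with fractal boundary.

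Our proof makes no use of a surface measure. Its main step, Theorem~\ref{thm:potential}, says that on balls much larger than $|\lambda|^{-1/2}$ a solution of the homogeneous resolvent problem is close to a potential flow. Such flows are controlled by the Helmholtz projection. On much smaller balls the solution is close to a stationary Stokes flow. The two approximations are combined by the real-variable method of Caffarelli--Peral \cite{CP} and Shen \cite{Shen05,ShenBook}. The separation into large and small scales is modelled on homogenization theory \cite{AL}, and the importance of the scale $|\lambda|^{-1/2}$ for the pressure was emphasized by Geng and Shen \cite{GS2}. For the functional calculus we adopt the idea of \cite{KW} of comparing $A$ with a Laplacian in $L^2$ and interpolating.

Two limitations should be mentioned. For $|1/p-1/2|>1/d$ we need an additional estimate for stationary solutions (Theorem~\ref{thm:general}), and we do not prove that it is necessary. Moreover, the equivalence above concerns arbitrary data in $L^p$. For solenoidal data the resolvent estimate can hold without the Helmholtz decomposition \cite{BGMST,Shen26}.

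\subsubsection*{Overview}
\begin{itemize}
\item Section~\ref{sec:prel} collects the geometric and real-variable tools.
\item Section~\ref{sec:helm} contains estimates for the Helmholtz projection.
\item Section~\ref{sec:pot} compares resolvents with potential flows.
\item Section~\ref{sec:main} proves the resolvent estimates and the boundedness of the $H^\infty$-calculus.
\item Section~\ref{sec:counter} gives the counterexample.
\end{itemize}

\subsubsection*{Notation}
The letter $B$ denotes an open ball in $\R^d$ with arbitrary centre and radius $r$, and $\kappa B$ is its concentric dilate. Functions on $\Omega$, and their gradients taken in $\Omega$, are extended by zero. We write $(\cdot,\cdot)$ for the $L^2$ inner product and
\[
\|f\|_B=\|f\|_{L^2(B)},\qquad
\av{f}_{s,B}=|B|^{-1/s}\|f\|_{L^s(B)},\qquad
\|f\|_{(r)}=\|f\|_2+r\|\nabla f\|_2 .
\]
A cut-off function for $B$ is a $\chi\in C_c^\infty(2B)$ with $0\le\chi\le1$, $\chi=1$ on $B$ and $|\nabla^k\chi|\lesssim r^{-k}$ for $k=1,2$. We put $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$. Constants implied by $\lesssim$ may depend on $d$, on exponents and angles, and on the constants in the hypotheses on $\Omega$ and $\mu$. They never depend on balls or on $\lambda$.

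\section{Preliminaries}\label{sec:prel}

\subsection{Inner uniform domains}

Let $\delta(x)=\dist(x,\partial\Omega)$, and let $d_\Omega(x,y)$ be the infimum of the lengths $\ell(\gamma)$ of curves $\gamma$ in $\Omega$ from $x$ to $y$. We write $B_\Omega(y,\rho)$ for the balls of this metric and $r_\Omega\in(0,\infty]$ for its diameter. A domain $\Omega\subsetneq\R^d$ is \emph{inner uniform} with constant $c_0$ if any $x,y\in\Omega$ can be joined by a curve $\gamma$ in $\Omega$ with
\[
\ell(\gamma)\le c_0d_\Omega(x,y),\qquad
\min\{\ell(\gamma_{xz}),\ell(\gamma_{zy})\}\le c_0\delta(z)\quad(z\in\gamma).
\]
We call such a curve \emph{uniform}, and refer to \cite{GSC} for examples. A bounded domain $D$ is a \emph{John domain} with constant $c$ if every $x\in D$ can be joined to a fixed $x_0\in D$ by a curve $\gamma$ with $\ell(\gamma_{xz})\le c\dist(z,\partial D)$ for $z\in\gamma$.

\emph{In Sections~\ref{sec:prel}--\ref{sec:main} the domain $\Omega$ is inner uniform.}

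\begin{lemma}\label{lem:geom}
There are $M,\Lambda\ge2$ and $\alpha>0$, depending only on $d$ and $c_0$, such that the following hold for every ball $B$.
\begin{enumerate}[$(1)$]
\item $B\cap\Omega$ is a disjoint union of at most $M$ open sets. Each of them lies in a John domain $D\subseteq\Lambda B\cap\Omega$ which has constant $M$ and contains a ball of radius $\min\{r,r_\Omega\}/M$.
\item $|\{x\in B:\delta(x)<\tau\}|\lesssim(\tau/r)^\alpha|B|$ for all $\tau>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in\Omega$, $\rho>0$ and $\rho'=\min\{\rho,r_\Omega\}$. Join $y$ by a uniform curve to a point at inner distance $\rho'/4$, and let $x_0$ be the point at arc length $\rho'/8$ from $y$. Then
\begin{equation}\label{eq:cork}
B(x_0,\rho'/(8c_0))\subseteq B_\Omega(y,\rho'/4).
\end{equation}
Join each $x\in B_\Omega(y,\rho)$ to $x_0$ by a uniform curve $\gamma$, so that $\ell(\gamma)\le2c_0\rho'$. For $z\in\gamma$, either $\ell(\gamma_{xz})\le c_0\delta(z)$, or $|z-x_0|\le c_0\delta(z)$ and hence $\rho'\lesssim\delta(z)$. In both cases $\ell(\gamma_{xz})\lesssim\delta'(z):=\min\{\delta(z),\rho'\}$. Let $D$ be the union of the balls $B(z,\delta'(z))$ over all these curves. Moving radially to $z$ and then along $\gamma$, and using that $\delta'$ is $1$-Lipschitz, we see that $D$ is a John domain with controlled constant. Also $B_\Omega(y,\rho)\subseteq D\subseteq B(y,C\rho)\cap\Omega$.

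Now take a maximal set of points $y_i\in B\cap\Omega$ with mutual inner distances at least $r$. If there is more than one point, then $r\le r_\Omega$, and \eqref{eq:cork} applied to the disjoint sets $B_\Omega(y_i,r/2)\subseteq2B$ bounds their number by some $M_0(d,c_0)$. The sets $B_\Omega(y_i,r)$ cover $B\cap\Omega$, and each component of their union lies in some $B_\Omega(y_i,2M_0r)$. This proves (1).

Every ball $B$ contains a ball of comparable radius which misses $\partial\Omega$. This is clear if $\frac12B\cap\Omega=\emptyset$ or $r_\Omega<r/4$, and otherwise it follows from \eqref{eq:cork}. So there is a $k$ such that, whenever a cube is divided into $k^d$ equal cubes, one of them has its concentric triple disjoint from $\partial\Omega$. Removing that cube and iterating gives (2).
\end{proof}

Let $\mathcal C(B)$ be the space of locally constant functions on $B\cap\Omega$ with finitely many values.

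\begin{lemma}[Poincar\'e and Ne\v cas inequalities]\label{lem:PN}
Let $B$ be a ball.
\begin{enumerate}[$(1)$]
\item Let $1\le a\le s<\infty$ and $1/a-1/s\le1/d$. If $\nabla\phi\in L^a(\Lambda B\cap\Omega)$, then $\av{\phi-c}_{s,B}\lesssim r\av{\nabla\phi}_{a,\Lambda B}$ for some $c\in\mathcal C(B)$. If $r\le2r_\Omega$, then also $\av{\phi}_{s,B}\lesssim\av{\phi}_{a,\Lambda B}+r\av{\nabla\phi}_{a,\Lambda B}$.
\item Let $\pr$ be a distribution with $|(\nabla\pr,v)|\le N\|\nabla v\|_2$ for all $v\in C_c^\infty(\Lambda B\cap\Omega)^d$. Then $\|\pr-c\|_B\lesssim N$ for some $c\in\mathcal C(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a John domain $D$ the Sobolev--Poincar\'e inequality holds \cite{Boj}. Moreover, every $g\in C_c^\infty(D)$ with mean zero equals $\dv v$ for some $v\in C_c^\infty(D)^d$ with $\|\nabla v\|_2\lesssim\|g\|_2$, see \cite{ADM} and \cite[Theorem~5.2]{DRS}. The constants depend only on $d$, the exponents and the John constant. Apply these facts on the domains of Lemma~\ref{lem:geom}(1), the second one by duality.
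\end{proof}

For $\tau>0$ let $B_i$ be the balls of radius $\tau$ with centres in $\tau d^{-1/2}\Z^d$, and let $(\varphi_i)$ be a subordinate smooth partition of unity with $|\nabla\varphi_i|\lesssim1/\tau$. Given a function $\phi$ on $\Omega$ and $c_i\in\mathcal C(B_i)$, the function $\phi_1=\sum_ic_i\varphi_i$ is smooth in $\Omega$, and
\begin{equation}\label{eq:partition}
\phi-\phi_1=\sum_i(\phi-c_i)\varphi_i,\qquad
\nabla\phi_1=\sum_i(c_i-\phi)\nabla\varphi_i .
\end{equation}

\subsection{Real-variable tools}

The first result is Gehring's lemma in the form of \cite[Chapter~V]{Gia}, combined with a covering argument.

\begin{lemma}\label{lem:gehring}
Let $1\le a<s<\infty$ and $\kappa\ge2$. Suppose that $F\in L^s_{\rm loc}(2B)$ and
\[
\av{F}_{s,B'}\le N\big(\av{F}_{a,\kappa B'}+\av{G}_{s,\kappa B'}\big)
\]
for all balls $B'$ with $\kappa B'\subseteq2B$. Then there is a $q_1=q_1(d,a,s,\kappa,N)>s$ such that $\av{F}_{q,B}\lesssim\av{F}_{a,2B}+\av{G}_{q,2B}$ for $s\le q\le q_1$.
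\end{lemma}

The second is \cite[Theorem~4.2.3]{ShenBook}, after adjusting the dilation factors by covering and letting the base ball exhaust $\R^d$.

\begin{lemma}[Extrapolation]\label{lem:shen}
Let $2<s<q<\infty$ and $\kappa,N\ge1$. There is an $\eta=\eta(d,s,q,\kappa,N)>0$ with the following property. Let $F\in L^2(\R^d)$ and $G\in L^s(\R^d)$ be nonnegative. Suppose that on every ball $B$ we have $F\le F_1+F_2$, where
\[
\av{F_1}_{q,B}\le N\av{F}_{2,\kappa B}+\av{G}_{2,\kappa B},\qquad
\av{F_2}_{2,B}\le\eta\av{F}_{2,\kappa B}+\av{G}_{2,\kappa B}.
\]
Then $\|F\|_s\lesssim\|G\|_s$.
\end{lemma}

\subsection{The Stokes operator}

For an open set $U$ let $\Cs(U)$ be the space of divergence-free fields in $C_c^\infty(U)^d$. Its closures in $L^p$ and in $H^1$ are denoted by $L^p_\sigma(U)$ and $V(U)$. By de Rham's theorem, a distribution which annihilates $\Cs(U)$ is a gradient. In particular, the orthogonal complement of $L^2_\sigma(\Omega)$ consists of all gradients that belong to $L^2(\Omega)^d$. The \emph{Helmholtz projection} $P$ is the orthogonal projection onto $L^2_\sigma(\Omega)$. We consider the condition
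\begin{equation*}
\|Pf\|_p\lesssim\|f\|_p,\qquad f\in L^2(\Omega)^d\cap L^p(\Omega)^d. \tag{$\mathrm H_p$}
\end{equation*}
By duality and interpolation it implies \Hp{s} for all $s$ between $p$ and $p'$.

Let $\mu\in L^\infty(\Omega;\mathcal L(\C^{d\times d}))$ and $\fa(u,v)=(\mu\nabla u,\nabla v)$. We assume that
\[
\operatorname{Re}\fa(u,u)\gtrsim\|\nabla u\|_2^2,\qquad u\in H^1_0(\Omega)^d,
\]
and let $\omega\in[0,\pi/2)$ be the supremum of $|\arg\fa(u,u)|$ over all nonzero $u\in H^1_0(\Omega)^d$. The \emph{Stokes operator} $A$ is the operator in $L^2_\sigma(\Omega)$ associated with $\fa$ on $V(\Omega)$. It is injective and sectorial, and $A^*$ is the Stokes operator with coefficients $\mu^*$.

Fix $\theta\in(0,\pi-\omega)$. For $\lambda\in\Sigma_\theta$ we always write
\[
t=|\lambda|^{-1/2},\qquad R(\lambda)=\lambda(\lambda+A)^{-1}P .
\]
For $f\in L^2(\Omega)^d$ the field $u=R(\lambda)f$ satisfies $\|u\|_{(t)}\lesssim\|f\|_2$, and there is a pressure $\pr$ with
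\begin{equation}\label{eq:res}
u-\lambda^{-1}\dv\mu\nabla u+\nabla\pr=f\quad\text{in }\Omega .
\end{equation}
Moreover, $R(\lambda)f\to Pf$ in $L^2$ as $\lambda\to\infty$, and $R(\lambda)f\to0$ as $\lambda\to0$.

\section{The Helmholtz projection}\label{sec:helm}

We start with an estimate of Meyers type.

\begin{lemma}\label{lem:meyers}
There is a $q_0=q_0(d,c_0)>2$ with $1/2-1/q_0\le1/d$ such that, for all balls $B$ and all $g\in L^2(\Omega)^d$,
\[
\av{Pg}_{q_0,B}\lesssim\av{Pg}_{2,2B}+\av{g}_{q_0,2B}.
\]
In particular, \Hp{q_0} holds.
\end{lemma}

\begin{proof}
Write $g-Pg=\nabla\phi$, and let $\chi$ be a cut-off function for $B$. Since $Pg$ is orthogonal to $\nabla(\chi^2(\phi-c))$ for $c\in\mathcal C(2B)$, Lemma~\ref{lem:PN}(1) gives
\[
\av{\nabla\phi}_{2,B}\lesssim r^{-1}\av{\phi-c}_{2,2B}+\av{g}_{2,2B}
\lesssim\av{\nabla\phi}_{2d/(d+2),2\Lambda B}+\av{g}_{2,2B}
\]
for a suitable $c$. Now use Lemma~\ref{lem:gehring}. For the last assertion, multiply by $|B|^{1/q_0}$ and let $r\to\infty$.
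\end{proof}

The next result says that $Pg$ has some positive smoothness across $\partial\Omega$ if $g\in H^1(\Omega)^d$, although $g$ satisfies no boundary condition.

\begin{proposition}\label{prop:K}
There is an $\eps=\eps(d,c_0)\in(0,1/2]$ such that the following hold for $0<t\le r$ and $g\in H^1(\Omega)^d$.
\begin{enumerate}[$(1)$]
\item There is a $v\in H^1_0(\Omega)^d$ with $\|Pg-v\|_2+t\|\nabla v\|_2\lesssim(t/r)^\eps\|g\|_{(r)}$.
\item Suppose that $\|e\|_2\le N$ and $|(e,v)|\le(t/r)N\|v\|_{(r)}$ for all $v\in H^1_0(\Omega)^d$. Then $|(Pe,g)|\lesssim(t/r)^\eps N\|g\|_{(r)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): Assume first that $r\le r_\Omega$, and put $\tau=\sqrt{tr}$. Choose $\zeta:\Omega\to[0,1]$ with $|\nabla\zeta|\le1/\tau$, $\zeta=0$ on $\{\delta\le\tau\}$ and $\zeta=1$ on $\{\delta\ge2\tau\}$. Let $v=\zeta Pg$. By H\"older's inequality and Lemmas~\ref{lem:geom}(2), \ref{lem:meyers} and \ref{lem:PN}(1), every ball $B$ of radius $r$ satisfies
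\[
\|Pg-v\|_B\lesssim(\tau/r)^{\alpha(1/2-1/q_0)}
\big(\|Pg\|_{2B}+\|g\|_{2\Lambda B}+r\|\nabla g\|_{2\Lambda B}\big).
\]
Summing the squares over a cover with bounded overlap gives the bound for $\|Pg-v\|_2$. Next, $g-Pg=\nabla\phi$ with $\Delta\phi=\dv g$. Interior estimates on balls of radius $\tau/2$ give
\[
\|\nabla^2\phi\|_{L^2(\{\delta>\tau\})}\lesssim\tau^{-1}\|\nabla\phi\|_2+\|\nabla g\|_2 .
\]
Hence $v\in H^1_0(\Omega)^d$ and $t\|\nabla v\|_2\lesssim(t/\tau)\|g\|_{(r)}=(t/r)^{1/2}\|g\|_{(r)}$.

If $r>r_\Omega$, then $\Omega$ is a bounded John domain and $P$ annihilates constants. So we may assume that $\|g\|_2\lesssim r_\Omega\|\nabla g\|_2$. If $t\le r_\Omega$, apply the first case with $r_\Omega$ in place of $r$. If $t>r_\Omega$, take $v=0$.

(2): With $v$ as in (1), write $(Pe,g)=(e,Pg-v)+(e,v)$ and note that $\|v\|_2\lesssim\|g\|_{(r)}$.
\end{proof}

A \emph{potential flow in $B$} is a field $\nabla h$, with $h\in H^1(B\cap\Omega)$, such that $(\nabla h,\nabla\phi)=0$ for all $\phi\in H^1(\Omega)$ which vanish outside a compact subset of $B$. The following argument is known from the theory of Riesz transforms and of the Neumann problem \cite{AC,Geng,Shen05}.

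\begin{lemma}\label{lem:RH}
Let $p>2$ and assume \Hp{p}. Then there is a $q>p$ such that $\av{\nabla h}_{q,B}\lesssim\av{\nabla h}_{2,2B}$ for all balls $B$ and all potential flows $\nabla h$ in $2B$.
\end{lemma}

\begin{proof}
Let $2<s\le p$ and $1/a=1/s+1/d$, so that $a>1$. Let $B'$ be a ball of radius $\rho$ with $2\Lambda B'\subseteq2B$, and let $\chi$ be a cut-off function for $B'$. For $g\in C_c^\infty(B'\cap\Omega)^d$ write $g-Pg=\nabla\phi$. Then $\|\nabla\phi\|_{s'}\lesssim\|g\|_{s'}$. After subtracting elements of $\mathcal C(2B')$ from $h$ and $\phi$, Lemma~\ref{lem:PN}(1) gives
\[
\|h\|_{L^s(2B')}\lesssim\|\nabla h\|_{L^a(2\Lambda B')},\qquad
\|\phi\|_{L^{a'}(2B')}\lesssim\|g\|_{s'} .
\]
Since $(\nabla h,\nabla(\chi\phi))=0$, we have
\[
(\nabla h,g)=(\nabla(\chi h),\nabla\phi)=(h\nabla\chi,\nabla\phi)-(\nabla h,\phi\nabla\chi).
\]
The right-hand side is bounded by $C\rho^{-1}\|\nabla h\|_{L^a(2\Lambda B')}\|g\|_{s'}$. Therefore $\av{\nabla h}_{s,B'}\lesssim\av{\nabla h}_{a,2\Lambda B'}$. Finitely many such steps lead from an exponent $a\le2$ to $s=p$, and Lemma~\ref{lem:gehring} finishes the proof.
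\end{proof}

\begin{lemma}\label{lem:range}
For $1<s<\infty$ we have $L^2_\sigma(\Omega)\cap L^s(\Omega)^d\subseteq L^s_\sigma(\Omega)$.
\end{lemma}

\begin{proof}
By the theorems of Hahn--Banach and de Rham, it is enough to show that the square integrable gradients are weakly dense among the gradients $\nabla\phi\in L^{s'}$. Let $\chi_n$ be a cut-off function for $B(0,n)$. By Lemma~\ref{lem:PN}(1) there are $c_n\in\mathcal C(B(0,2n))$ such that $\nabla(\chi_n(\phi-c_n))$ is bounded in $L^{s'}$, and this sequence converges weakly to $\nabla\phi$. So we may assume that $\phi$ has bounded support. By Lemma~\ref{lem:PN}(1) and \eqref{eq:partition} we can choose $\phi_1$ with $\|\phi-\phi_1\|_{s'}+\tau\|\nabla\phi_1\|_{s'}\lesssim\tau\|\nabla\phi\|_{s'}$. Then $\nabla\phi_1$ is bounded, has bounded support, and converges weakly to $\nabla\phi$ as $\tau\to0$.
\end{proof}

\section{Approximation by potential flows}\label{sec:pot}

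The aim of this section is the following theorem, which does not involve any $L^p$-hypothesis.

\begin{theorem}\label{thm:potential}
Let $\lambda\in\Sigma_\theta$ and let $B$ be a ball of radius $r\ge2t$. Let $u=R(\lambda)f$, where $f\in L^2(\Omega)^d$ vanishes on $4\Lambda B$. Then there is a potential flow $\nabla h$ in $2B$ with
\[
\|\nabla h\|_{2B}\lesssim\|u\|_{4\Lambda B},\qquad
\|u-\nabla h\|_B\lesssim(t/r)^{\eps/2}\|u\|_{4\Lambda B}.
\]
\end{theorem}

We need two lemmas. The first is a boundary version of an inequality of Giaquinta and Modica \cite{GM}.

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
Let $u\in V(\Omega)$ and $g\in L^2(\Omega)^d$ satisfy $\fa(u,v)=(g,v)$ for all $v\in\Cs(2B\cap\Omega)$. Then
\[
\|\nabla u\|_B\lesssim r^{-1}\|u\|_{2B}+r\|g\|_{2B}.
\]
\end{lemma}

\begin{proof}
There is a distribution $\pr$ with $\nabla\pr=g+\dv\mu\nabla u$ in $2B\cap\Omega$. Call a ball $B'$ of radius $\rho$ admissible if $4\Lambda B'\subseteq2B$. For such a ball, Lemma~\ref{lem:PN}(2) yields $c\in\mathcal C(2B')$ with
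\[
\|\pr-c\|_{2B'}\lesssim\rho\|g\|_{2B}+\|\nabla u\|_{2\Lambda B'} .
\]
If $\chi$ is a cut-off function for $B'$, then $\fa(u,\chi^2u)=(g,\chi^2u)+(\pr-c,u\cdot\nabla\chi^2)$ and
\begin{equation}\label{eq:comm}
|\fa(u,\chi^2u)-\fa(\chi u,\chi u)|\lesssim\rho^{-1}\|u\|_{2B'}\|\nabla u\|_{2B'}+\rho^{-2}\|u\|_{2B'}^2 .
\end{equation}
By ellipticity and Young's inequality, for every $\eta>0$,
\[
\rho\|\nabla u\|_{B'}\le\eta\rho\|\nabla u\|_{2\Lambda B'}+C_\eta\big(\|u\|_{2B}+r^2\|g\|_{2B}\big).
\]
Let $S<\infty$ be the supremum of the left-hand side over all admissible balls. The ball $2\Lambda B'$ is covered by a bounded number of balls of radius $\rho/2$ centred in it, and these are admissible. So the first term on the right is at most $C\eta S$. Taking $\eta$ small gives $S\lesssim\|u\|_{2B}+r^2\|g\|_{2B}$. Finally, cover $B$ by admissible balls of radius $r/(4\Lambda)$.
\end{proof}

\begin{lemma}[Splitting of the pressure]\label{lem:split}
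Let $u=R(\lambda)f$ and let $\pr$ be as in \eqref{eq:res}. Then $\pr=\pr_0+\pr_1$, where
\begin{equation}\label{eq:split}
t\|\nabla u\|_B+t^{-1}\|\pr_0\|_B+\|\nabla\pr_1\|_B\lesssim\|u\|_{2B}+\|f\|_{2B}
\end{equation}
for all balls of radius $r\ge3\Lambda t$. Moreover,
\begin{equation}\label{eq:eE}
e:=u-f+\nabla\pr_1=\dv E\quad\text{in }\Omega,\qquad E:=\lambda^{-1}\mu\nabla u-\pr_0I ,
\end{equation}
and $\|e\|_B+t^{-1}\|E\|_B$ obeys the same bound.
\end{lemma}

\begin{proof}
Use the partition in \eqref{eq:partition} with $\tau=t$. Lemma~\ref{lem:cacc} with $g=\lambda(f-u)$ and Lemma~\ref{lem:PN}(2) give $c_i\in\mathcal C(B_i)$ such that
\[
t\|\nabla u\|_{\Lambda B_i}+t^{-1}\|\pr-c_i\|_{B_i}\lesssim\|u\|_{2\Lambda B_i}+\|f\|_{2\Lambda B_i}.
\]
Put $\pr_1=\sum_ic_i\varphi_i$ and $\pr_0=\pr-\pr_1$. If $B_i$ meets $B$, then $2\Lambda B_i\subseteq2B$. So \eqref{eq:split} follows from \eqref{eq:partition} and bounded overlap. The identity \eqref{eq:eE} is a restatement of \eqref{eq:res}.
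\end{proof}

Letting $B$ exhaust $\R^d$, we obtain $\|e\|_2+t^{-1}\|E\|_2\lesssim\|f\|_2$ and $Pe=u-Pf$. Proposition~\ref{prop:K}(2) then gives an estimate which will be used in Section~\ref{sec:main}:
\begin{equation}\label{eq:weak}
|(R(\lambda)f-Pf,g)|\lesssim(t/r)^\eps\|f\|_2\|g\|_{(r)},\qquad r\ge t,\ g\in H^1(\Omega)^d .
\end{equation}

In the proof of the theorem we first show that $u-\nabla h$ is small in a weak sense. A quantitative form of the div-curl argument \cite{Murat} then shows that it is small in $L^2$.

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
By scaling we may assume that $r=1$. Put $N=\|u\|_{4\Lambda B}$. Lemma~\ref{lem:split} applies to the ball $2\Lambda B\supseteq4B$, with right-hand side $N$. Let $\chi_0$ be a cut-off function for $2B$, and decompose
\[
\chi_0e=w+\nabla\psi,\qquad w=P(\chi_0e).
\]
Then $\|w\|_2+\|\nabla\psi\|_2\lesssim N$. For $v\in H^1_0(\Omega)^d$ we have
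\[
|(\chi_0e,v)|=|(E,\nabla(\chi_0v))|\lesssim tN\|v\|_{(1)} .
\]
By Proposition~\ref{prop:K}(2),
\begin{equation}\label{eq:wweak}
|(w,g)|\lesssim t^\eps N\|g\|_{(1)},\qquad g\in H^1(\Omega)^d .
\end{equation}
The last two estimates give $|(\nabla\psi,v)|\lesssim t^\eps N\|\nabla v\|_2$ for $v\in C_c^\infty(2\Lambda B\cap\Omega)^d$. By Lemma~\ref{lem:PN} there are $c,c'\in\mathcal C(2B)$ with $\|\psi-c\|_{2B}\lesssim t^\eps N$ and $\|\pr_1-c'\|_{2B}\lesssim N$. On $2B\cap\Omega$ define
\[
h=(\psi-c)-(\pr_1-c'),\qquad\widetilde\pr=\pr_0+\psi-c .
\]
Then $\|h\|_{2B}+\|\nabla h\|_{2B}\lesssim N$ and $\|\widetilde\pr\|_{2B}\lesssim t^\eps N$. By \eqref{eq:eE} and \eqref{eq:res},
\[
u=w+\nabla h,\qquad w-\lambda^{-1}\dv\mu\nabla u+\nabla\widetilde\pr=0\qquad\text{in }2B\cap\Omega .
\]
Since $u,w\in L^2_\sigma(\Omega)$, the first identity shows that $\nabla h$ is a potential flow in $2B$.

Let $\chi$ be a cut-off function for $B$. Testing the second identity with $\chi^2u$ gives
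\[
(w,\chi^2u)+\lambda^{-1}\fa(u,\chi^2u)=(\widetilde\pr,u\cdot\nabla\chi^2)=O(t^\eps N^2).
\]
Because $w$ is orthogonal to $\nabla(\chi^2h)$, the estimate \eqref{eq:wweak} yields
\[
(w,\chi^2u)=\|\chi w\|_2^2-(w,h\nabla\chi^2)=\|\chi w\|_2^2+O(t^\eps N^2).
\]
By \eqref{eq:comm} and \eqref{eq:split}, replacing $\lambda^{-1}\fa(u,\chi^2u)$ by $\lambda^{-1}\fa(\chi u,\chi u)$ causes an error $O(tN^2)$. Altogether,
\[
\big|\,\|\chi w\|_2^2+\lambda^{-1}\fa(\chi u,\chi u)\big|\lesssim t^\eps N^2 .
\]
The second summand lies in $\overline{\Sigma_{\theta+\omega}}$, and $\theta+\omega<\pi$. Hence $\|\chi w\|_2^2\lesssim t^\eps N^2$.
\end{proof}

\section{Resolvent estimates and functional calculus}\label{sec:main}

A family $\mathcal T$ of operators is $R$-bounded on $L^p$ if and only if
\[
\Big\|\Big(\sum_j|T_jf_j|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p
\]
for all finite choices of $T_j\in\mathcal T$ and $f_j$. Bounds on $L^p$ for operators defined on $L^2$ always refer to functions in $L^2\cap L^p$. We refer to \cite{HNVW} for $R$-boundedness and the $H^\infty$-calculus.

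\begin{theorem}\label{thm:main}
Let $\Omega$ be inner uniform, let $p\in(1,\infty)$ and assume that $|1/p-1/2|\le1/d$. The following assertions are equivalent:
\begin{enumerate}[$(1)$]
\item \Hp{p} holds;
\item $\limsup_{\lambda\to+\infty}\|R(\lambda)\|_{L^p\to L^p}<\infty$;
\item for every $\theta<\pi-\omega$ the family $\{R(\lambda):\lambda\in\Sigma_\theta\}$ is $R$-bounded on $L^p(\Omega)^d$.
\end{enumerate}
If they hold, then the resolvents of $A$ extend to the resolvents of a sectorial operator $A_p$ in $L^p_\sigma(\Omega)$, which has a bounded $H^\infty(\Sigma_\nu)$-calculus for every $\nu\in(\omega,\pi)$. In particular, $-A_p$ generates a bounded analytic semigroup and $A_p$ has maximal regularity on $\R_+$.

The assertions hold for all $p\in[q_0',q_0]$, where $q_0=q_0(d,c_0)>2$.
\end{theorem}

We deduce this from a statement without restriction on the size of $p$. Call $v\in V(\Omega)$ a \emph{stationary flow in $B$} if $\fa(v,\phi)=0$ for all $\phi\in\Cs(B\cap\Omega)$, and consider the condition
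\begin{equation*}
\av{v}_{p,B}\lesssim\av{v}_{2,2B}\quad\text{for all balls $B$ and all stationary flows $v$ in $2B$.}\tag{$\mathrm S_p$}
\end{equation*}

\begin{theorem}\label{thm:general}
Let $p\in(2,\infty)$ and assume \Hp{p} and \Sp{p}. Then there is a $q>p$ such that, for every $s\in(2,q)$, assertion $(3)$ of Theorem~\ref{thm:main} and the conclusions on the functional calculus hold for $A$ with exponent $s$ and for $A^*$ with exponent $s'$.
\end{theorem}

By Lemmas~\ref{lem:gehring} and \ref{lem:RH}, the hypotheses of Theorem~\ref{thm:general} provide a $q>p$ such that $\av{v}_{q,B}\lesssim\av{v}_{2,2B}$ whenever $v$ is a potential flow or a stationary flow in $2B$. We fix this $q$ in the next two subsections.

\subsection{$R$-boundedness}

\begin{lemma}\label{lem:local}
Let $u=R(\lambda)f$ and let $B$ be a ball. Then $u=v+w$ on $B$, where
\begin{align*}
\av{v}_{q,B}&\lesssim\av{u}_{2,4\Lambda B}+\av{f}_{2,4\Lambda B},\\
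\av{w}_{2,B}&\lesssim\min\{t/r,r/t\}^{\eps/2}\av{u}_{2,4\Lambda B}+\av{f}_{2,4\Lambda B}.
\end{align*}
\end{lemma}

\begin{proof}
Let $r\ge2t$. Put $u'=R(\lambda)(f\mathbf 1_{\R^d\setminus4\Lambda B})$, so that $\|u-u'\|_2\lesssim\|f\|_{4\Lambda B}$. Let $v$ be the potential flow which Theorem~\ref{thm:potential} associates with $u'$, and let $w=u-v$.

Let $r<2t$. By the Lax--Milgram lemma there is a $w\in V(2B\cap\Omega)$ with $\fa(w,\phi)=\lambda(f-u,\phi)$ for all $\phi\in V(2B\cap\Omega)$. Poincar\'e's inequality in $H^1_0(2B)$ gives $\|w\|_2\lesssim(r/t)^2\|f-u\|_{2B}$, and $v=u-w$ is a stationary flow in $2B$.
\end{proof}

The error in Lemma~\ref{lem:local} is not small when $r$ is comparable to $t$. We therefore extrapolate twice, first above and then below the scale $t$. For $\rho>0$ put $m_\rho u(x)=\av{u}_{2,B(x,\rho)}$. For every ball $B$ of radius $r$,
\begin{align}
\sup_Bm_\rho u&\lesssim\av{m_\rho u}_{2,2B}&&\text{if }\rho\ge r,\label{eq:ma}\\
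\av{m_\rho u}_{a,B}&\lesssim\av{u}_{a,2B}&&\text{if }\rho\le r,\ a\ge2,\label{eq:mb}\\
\av{u}_{2,B}&\lesssim(1+\rho/r)^{d/2}\av{m_\rho u}_{2,B}&&\text{for all }\rho .\label{eq:mc}
\end{align}
These follow from Fubini's theorem and Jensen's inequality. For \eqref{eq:ma} note that $|B(y,\rho)\cap2B|\gtrsim r^d$ whenever $B(y,\rho)$ meets $B$. For \eqref{eq:mc} note that $|B(y,\rho)\cap B|\gtrsim\min\{\rho,r\}^d$ for $y\in B$.

\begin{proposition}\label{prop:Rbdd}
For $2<s<q$ the family $\{R(\lambda):\lambda\in\Sigma_\theta\}$ is $R$-bounded on $L^s(\Omega)^d$.
\end{proposition}

\begin{proof}
Let $u_j=R(\lambda_j)f_j$ for finitely many $\lambda_j\in\Sigma_\theta$ and $f_j\in L^2\cap L^s$, and put $t_j=|\lambda_j|^{-1/2}$. Let $L\ge1$ be a large number, write $m_j=m_{Lt_j}$, and define
\[
F=\Big(\sum_j(m_ju_j)^2\Big)^{1/2},\qquad
\widetilde F=\Big(\sum_j|u_j|^2\Big)^{1/2},\qquad
G=\Big(\sum_j|f_j|^2\Big)^{1/2}.
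\]
Both $F$ and $\widetilde F$ belong to $L^2(\R^d)$. The constants in the local estimates below do not depend on $L$.

\emph{Step I. Large scales.} Given $B$, let $J=\{j:Lt_j\le r\}$. For $j\in J$ decompose $u_j=v_j+w_j$ on $2B$ by Lemma~\ref{lem:local}. On $B$ we then have $F\le F_1+F_2$ with
\[
F_1=\Big(\sum_{j\notin J}(m_ju_j)^2\Big)^{1/2}+\Big(\sum_{j\in J}(m_jv_j)^2\Big)^{1/2},\qquad
F_2=\Big(\sum_{j\in J}(m_jw_j)^2\Big)^{1/2}.
\]
By \eqref{eq:ma}, the first term of $F_1$ is at most $C\av{F}_{2,2B}$ on $B$. For the other terms we use Minkowski's inequality, \eqref{eq:mb} and Lemma~\ref{lem:local}. By \eqref{eq:mc} we also have $\sum_{j\in J}\av{u_j}_{2,8\Lambda B}^2\lesssim\av{F}_{2,8\Lambda B}^2$. This gives
\[
\av{F_1}_{q,B}\lesssim\av{F}_{2,8\Lambda B}+\av{G}_{2,8\Lambda B},\qquad
\av{F_2}_{2,B}\lesssim L^{-\eps/2}\av{F}_{2,8\Lambda B}+\av{G}_{2,8\Lambda B}.
\]
If $L$ is large enough, Lemma~\ref{lem:shen} yields $\|F\|_s\lesssim\|G\|_s$.

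\emph{Step II. Small scales.} Given $B$, now let $J=\{j:t_j\ge Lr\}$. For $j\in J$ decompose $u_j=v_j+w_j$ on $B$ by Lemma~\ref{lem:local}. Then $\widetilde F\le F_1+F_2$ on $B$ with
\[
F_1=\Big(\sum_{j\in J}|v_j|^2\Big)^{1/2},\qquad
F_2=\Big(\sum_{j\in J}|w_j|^2\Big)^{1/2}+\Big(\sum_{j\notin J}|u_j|^2\Big)^{1/2}.
\]
For $j\notin J$ we have $Lt_j/r\le L^2$, so \eqref{eq:mc} bounds the $L^2$-average of the last term by $CL^d\av{F}_{2,B}$. Consequently,
\begin{align*}
\av{F_1}_{q,B}&\lesssim\av{\widetilde F}_{2,4\Lambda B}+\av{G}_{2,4\Lambda B},\\
\av{F_2}_{2,B}&\lesssim L^{-\eps/2}\av{\widetilde F}_{2,4\Lambda B}+\av{G+L^dF}_{2,4\Lambda B}.
\end{align*}
Fix $L$ so large that Lemma~\ref{lem:shen} applies in both steps. Then $\|\widetilde F\|_s\lesssim\|G\|_s+\|F\|_s\lesssim\|G\|_s$.
\end{proof}

Letting $\lambda\to\infty$ and using Fatou's lemma, we see that \Hp{s} holds for $2<s<q$.

\subsection{The $H^\infty$-calculus}

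We regard $P$ and $R(\lambda)$ as operators on $L^2(\R^d)^d$ by restriction and extension by zero. With the Laplacian on $\R^d$ we set
\[
R_0(\lambda)=\lambda(\lambda-\Delta)^{-1},\qquad T(\lambda)=R(\lambda)-PR_0(\lambda).
\]
Let $(\Delta_j)_{j\in\Z}$ be self-adjoint Littlewood--Paley operators, localized at frequency $2^j$, with $\sum_j\Delta_j^2=I$.

\begin{lemma}\label{lem:orth}
If $\lambda\in\Sigma_\theta$ and $4^k\le|\lambda|\le4^{k+1}$, then
\[
\|\Delta_jT(\lambda)\|_{L^2\to L^2}+\|T(\lambda)\Delta_j\|_{L^2\to L^2}\lesssim2^{-\eps|j-k|}.
\]
\end{lemma}

\begin{proof}
Put $r=2^{-j}$ and omit $\lambda$ from the notation. We use the elementary bounds
\[
\|\Delta_jv\|_2\lesssim r\|\nabla v\|_2,\quad
\|(I-R_0)v\|_2\lesssim t\|\nabla v\|_2,\quad
\|\Delta_jf\|_{(r)}+\|R_0f\|_{(t)}\lesssim\|f\|_2 .
\]
Recall that $H^1_0(\Omega)\subseteq H^1(\R^d)$, and that $R^*$ and $R_0^*$ satisfy the same estimates as $R$ and $R_0$.

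Let $r\le t$. Then $\Delta_jR$, $R\Delta_j$ and $R_0\Delta_j$ have norm $O(r/t)$. Apply Proposition~\ref{prop:K}(1), with $r$ and $t$ interchanged, to $g=R_0f$. This gives
\[
\|\Delta_jPR_0f\|_2\lesssim\|Pg-v\|_2+r\|\nabla v\|_2\lesssim(r/t)^\eps\|f\|_2 .
\]

Let $r>t$, and write $T=(R-P)+P(I-R_0)$. By \eqref{eq:weak} for $\mu$ and for $\mu^*$, the operators $\Delta_j(R-P)$ and $(R-P)\Delta_j$ have norm $O((t/r)^\eps)$. The operator $(I-R_0)\Delta_j$ has norm $O(t/r)$. Finally, Proposition~\ref{prop:K}(1) with $g=\Delta_jf$ gives
\[
\|(I-R_0)^*P\Delta_jf\|_2\lesssim\|Pg-v\|_2+t\|\nabla v\|_2\lesssim(t/r)^\eps\|f\|_2 ,
\]
which is the required bound for the adjoint of $\Delta_jP(I-R_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $2<s<s_1<q$. The $R$-boundedness is Proposition~\ref{prop:Rbdd}. By Lemma~\ref{lem:range}, the operators $\lambda^{-1}R(\lambda)$ form a pseudo-resolvent on $L^s_\sigma(\Omega)$. For $f\in\Cs(\Omega)$, H\"older's inequality between $L^2$ and $L^{s_1}$ shows that $R(\lambda)f\to f$ in $L^s$ as $\lambda\to\infty$, and that $R(\lambda)f\to0$ as $\lambda\to0$. Hence $\lambda^{-1}R(\lambda)=(\lambda+A_s)^{-1}$ for a sectorial operator $A_s$ which is injective and has dense domain and range.

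Let $\omega<\nu'<\nu<\pi$, choose $\theta\in(\pi-\nu',\pi-\omega)$, and let $\Gamma=\partial\Sigma_{\nu'}$. Let $\varphi$ be holomorphic on $\Sigma_\nu$, with $|\varphi|\le1$ and polynomial decay at $0$ and $\infty$. Then
\[
\varphi(A)P-P\varphi(-\Delta)=\sum_{k\in\Z}T_k,\qquad
T_k=\frac1{2\pi i}\int_{\Gamma\cap\{4^k\le|z|<4^{k+1}\}}\varphi(z)T(-z)\,\frac{dz}z ,
\]
with convergence in operator norm on $L^2$. By Mihlin's theorem and \Hp{s}, the operator $P\varphi(-\Delta)$ is bounded on $L^s$, uniformly in $\varphi$. It remains to estimate finite sums of the $T_k$.

For $m,n\in\Z$ consider the diagonal operator
\[
\mathcal D_{m,n}(f_k)_k=(\Delta_{k+n}T_k\Delta_{k+m}f_k)_k .
\]
By Lemma~\ref{lem:orth}, its norm on $L^2(\ell^2)$ is $O(2^{-\eps(|m|+|n|)/2})$. The families $\{R(\lambda)\}$, $\{R_0(\lambda)\}$ and $\{\Delta_j\}$ are $R$-bounded on $L^{s_1}$, and $P$ is bounded there. By Minkowski's inequality, the norm of $\mathcal D_{m,n}$ on $L^{s_1}(\ell^2)$ is therefore $O(1)$. By interpolation, its norm on $L^s(\ell^2)$ is $O(2^{-\beta(|m|+|n|)})$ for some $\beta>0$. The Littlewood--Paley inequality now gives
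\[
\Big|\sum_k(T_kf,g)\Big|
=\Big|\sum_{m,n}\sum_k(\Delta_{k+n}T_k\Delta_{k+m}\Delta_{k+m}f,\Delta_{k+n}g)\Big|
\lesssim\|f\|_s\|g\|_{s'} .
\]
Thus $\|\varphi(A)P\|_{L^s\to L^s}\lesssim1$, which is the boundedness of the calculus. Maximal regularity follows from \cite{Weis}, since $\omega<\pi/2$.

Taking adjoints gives the $R$-boundedness and the bound on the calculus for $A^*$ on $L^{s'}$. The realization of $A^*$ in $L^{s'}_\sigma(\Omega)$ is constructed as above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $p=2$ is standard. Clearly (3) implies (2). Also (2) implies (1), by Fatou's lemma, since $R(\lambda)f\to Pf$ in $L^2$. Assume (1) with $p>2$. Since $1/2-1/p\le1/d$, Sobolev's inequality on $B$ and Lemma~\ref{lem:cacc} show that
\[
\av{v}_{p,B}\lesssim\av{v}_{2,B}+r\av{\nabla v}_{2,B}\lesssim\av{v}_{2,2B}
\]
for stationary flows $v$ in $2B$. So \Sp{p} holds and Theorem~\ref{thm:general} applies. If $p<2$, apply it to $\mu^*$ and $p'$. The last assertion is contained in Lemma~\ref{lem:meyers}.
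\end{proof}

\begin{example}
Bounded Reifenberg flat domains are uniform \cite{LMS}, and for each $p$ they satisfy \Hp{p} if the flatness parameter is small enough \cite{BW}. Hence on every sufficiently flat bounded Reifenberg domain in $\R^3$ the conclusions of Theorem~\ref{thm:main} hold for $6/5\le p\le6$ and all admissible $\mu$. Such a domain need not have finite perimeter.
\end{example}

\section{A counterexample on a John domain}\label{sec:counter}

From now on $\mu=I$. Let $\Pi=\{x\in\R^d:x_d=0\}$. We call a compact set $K\subseteq\Pi$ \emph{thin} if it has $(d-1)$-dimensional measure zero.

\begin{theorem}\label{thm:counter}
For every $d\ge2$ there is a thin set $K\subseteq B(0,1/2)$ such that $\Omega=B(0,1)\setminus K$ is a John domain with the following properties.
\begin{enumerate}[$(1)$]
\item The Helmholtz decomposition of $L^p(\Omega)^d$ exists for every $p\in(1,\infty)$.
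\item For every $p\in(1,\infty)\setminus\{2\}$,
\[
\limsup_{\lambda\to+\infty}\ \sup_{0\ne f\in\Cs(\Omega)}\frac{\|\lambda(\lambda+A)^{-1}f\|_p}{\|f\|_p}=\infty .
\]
In particular, the Stokes semigroup does not induce a $C_0$-semigroup on $L^p_\sigma(\Omega)$.
\end{enumerate}
\end{theorem}

The construction exploits the difference between measure and capacity, as in the theory of finely perforated screens \cite{MK}. A thin set is invisible to the Helmholtz projection, but it can act as a solid wall on a viscous flow.

\begin{lemma}\label{lem:thin}
Let $K$ be thin and $1<s<\infty$.
\begin{enumerate}[$(1)$]
\item If $B$ is a ball containing $K$, then $L^s_\sigma(B\setminus K)=L^s_\sigma(B)$, and $B\setminus K$ and $B$ have the same gradient fields in $L^s$.
\item $\Cs(\R^d\setminus K)$ is dense in $L^2_\sigma(\R^d)\cap L^s$ for the norm $\|\cdot\|_2+\|\cdot\|_s$.
\end{enumerate}
\end{lemma}

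\begin{proof}
Let $\phi$ be a distribution off $K$ whose gradient is integrable up to $K$. Then $\phi\in W^{1,1}$ on small half-balls on either side of $\Pi$, and the two traces agree off $K$, hence almost everywhere. So $\phi$ is weakly differentiable across $K$. By the theorems of de Rham and Hahn--Banach this proves (1) and reduces (2) to $K=\emptyset$. In that case, a smooth Fourier cut-off allows us to assume that $f=\dv W$, where $W\in W^{1,2}\cap W^{1,s}$ is an antisymmetric matrix field. Now approximate $W$ by antisymmetric test fields.
\end{proof}

For $\lambda>0$ and a closed subspace $W\subseteq H^1(\R^d)^d$, let $R_W(\lambda)f$ be the element $u\in W$ with
\begin{equation}\label{eq:RW}
(u,v)+\lambda^{-1}(\nabla u,\nabla v)=(f,v),\qquad v\in W.
\end{equation}
This is the orthogonal projection of $(I-\lambda^{-1}\Delta)^{-1}f$ onto $W$ for the inner product on the left of \eqref{eq:RW}. The operator $R_W(\lambda)$ is self-adjoint on $L^2(\R^d)^d$. As $\lambda\to\infty$, it converges strongly to the orthogonal projection onto the $L^2$-closure of $W$. For an open set $U$ we write $R_U=R_{V(U)}$.

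\begin{proposition}\label{prop:model}
Let $p\in(2,\infty)$ and $n\in\N$. There are a thin set $K$, a number $\lambda>0$ and $f,g\in\Cs(\R^d\setminus K)$ such that
\[
|(R_{\R^d\setminus K}(\lambda)f,g)|>n\|f\|_p\|g\|_{p'} .
\]
\end{proposition}

\begin{proof}
Suppose not. The Helmholtz projection $P_0$ of $\R^d$ is bounded on $L^p$ and $L^{p'}$, and $R_{\R^d\setminus K}(\lambda)=P_0R_{\R^d\setminus K}(\lambda)P_0$. By Lemma~\ref{lem:thin}(2) there is a $C$ such that
\begin{equation}\label{eq:unif}
\|R_{\R^d\setminus K}(\lambda)\|_{L^p\to L^p}\le C\qquad\text{for all thin $K$ and all }\lambda>0 .
\end{equation}

\emph{Step I. Thin sets approximate a wall with a slit.} For $0<r<1/16$ let
\[
S_r=\{x\in\Pi:|x|\le1,\ |x_1|\ge r\}.
\]
Let $\nu$ be the probability measure on $\Pi$ which is the product of the ternary Cantor measure in $x_1$ and Lebesgue measure on $[0,1]^{d-2}$. Its support is thin. Since $\nu(B(x,\rho))\lesssim\rho^{d-2+\log2/\log3}$, it belongs to $H^{-1}(\R^d)$. Let $\nu_{a,\tau}$ be its image under $x\mapsto a+\tau x$. Enumerate the measures $\nu_{a,\tau}$ with rational $a\in\Pi$ and rational $\tau>0$ which are supported in $S_r$, and let $K_m$ be the union of the first $m$ supports. Put
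\[
W=\bigcap_mV(\R^d\setminus K_m)\supseteq V(\R^d\setminus S_r).
\]

Every $u\in W$ is annihilated by all the enumerated measures. The function $a\mapsto\nu_{a,\tau}(u)$ is continuous on $\Pi$. It is the convolution of the trace of $u$ with an approximate identity, so it converges to this trace in $L^2(\Pi)$ as $\tau\to0$. Hence the trace of $u$ vanishes almost everywhere on $S_r$.

Let $Q_r$ be the orthogonal projection onto the $L^2$-closure of $W$. The spaces $V(\R^d\setminus K_m)$ decrease, so $R_{\R^d\setminus K_m}(\lambda)\to R_W(\lambda)$ strongly on $L^2$. Letting $m\to\infty$ and then $\lambda\to\infty$ in \eqref{eq:unif}, we obtain $\|Q_r\|_{L^p\to L^p}\le C$.

\emph{Step II. Closing the slit.} Choose $\psi\in C_c^\infty(B(0,1/2))$ with $\psi=1$ near $0$, and put
\[
\phi=\mathbf 1_{\{x_d>0\}}\psi,\qquad g=\mathbf 1_{\{x_d>0\}}\nabla\psi .
\]
Write $\rho=(x_1^2+x_d^2)^{1/2}$. Let $\zeta_r$ be the continuous function which is $0$ for $\rho\le2r$, is $1$ for $\rho\ge\sqrt r$, and is affine in $\log\rho$ in between. Then $g_r=\mathbf 1_{\{x_d>0\}}\nabla(\zeta_r\psi)$ converges to $g$ in $L^2$ as $r\to0$. On $\Pi$ the function $\zeta_r\psi$ is supported in $S_r$. So Step~I and the divergence theorem on the half-space give $g_r\perp W$, and therefore $\|Q_rg\|_2\le\|g-g_r\|_2\to0$. Fix $s\in(2,p)$. Since $Q_rg$ is bounded in $L^p$, it follows that $Q_rg\to0$ in $L^s$.

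The field $g-Q_rg$ is orthogonal to $\Cs(\R^d\setminus S_r)$. Hence it equals $\nabla\phi_r$ for some $\phi_r\in W^{1,s}_{\rm loc}(\R^d\setminus S_r)$. The domain
\[
U=B(0,2)\setminus\{x\in\Pi:|x|\le1\}
\]
is the union of two half-balls and a spherical shell which overlaps both, so it supports the Poincar\'e inequality. After adding constants, $\phi_r\to\phi$ in $W^{1,s}(U)$. Because $s>2$, the traces from the upper and from the lower half-ball on the set $\{x_1=x_d=0,\ |x|<1/2\}$, which has codimension two, are continuous on $W^{1,s}(U)$. The two traces of $\phi_r$ coincide, since this set has positive distance from $S_r$. The two traces of $\phi$ are $\psi$ and $0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $K,\lambda,f,g$ be as in Proposition~\ref{prop:model}. Let $\rho$ be so large that $B(0,\rho)$ contains $K$ and the supports of $f$ and $g$. Consider the open sets $U$ with
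\begin{equation}\label{eq:sandwich}
B(0,\rho)\setminus K\subseteq U\subseteq\R^d\setminus K .
\end{equation}
The corresponding spaces $V(\cdot)$ are nested. So, in the norm given by \eqref{eq:RW}, $R_U(\lambda)f$ is at least as close to $R_{\R^d\setminus K}(\lambda)f$ as $R_{B(0,\rho)\setminus K}(\lambda)f$ is. The latter distance tends to zero as $\rho\to\infty$. Hence we can fix $\rho$ such that
\begin{equation}\label{eq:robust}
\inf_U|(R_U(\lambda)f,g)|>n\|f\|_p\|g\|_{p'},
\end{equation}
where the infimum is taken over all $U$ satisfying \eqref{eq:sandwich}. With the same data, \eqref{eq:robust} remains true for all exponents near $p$. For each $n$, countably many such neighbourhoods cover $(2,\infty)$. We thus obtain a sequence $(K_j,\lambda_j,f_j,g_j,\rho_j)_{j\ge1}$ such that, for all $p>2$ and $n\in\N$, \eqref{eq:robust} holds for some $j$.

Put $a_j=2^{-j-1}e_1$. Choose $\tau_j>0$ so small that $\tau_j\rho_j\le2^{-j-4}$ and $\lambda_j\tau_j^{-2}\ge j$. The balls $B(a_j,\tau_j\rho_j)$ are then disjoint, and
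\[
K=\{0\}\cup\bigcup_j(a_j+\tau_jK_j)
\]
is a thin subset of $B(0,1/2)$. Let $\Omega=B(0,1)\setminus K$. Joining points with $\pm x_d\ge0$ to $\pm e_d/2$ by segments, and these two points by a fixed curve, shows that $\Omega$ is a John domain. Assertion (1) follows from Lemma~\ref{lem:thin}(1) and the Helmholtz decomposition in the ball.

The set $\tau_j^{-1}(\Omega-a_j)$ satisfies \eqref{eq:sandwich} for the $j$-th data. Both sides of \eqref{eq:robust} scale in the same way. So for all $p>2$ and $n\in\N$ there are an index $j$ and $f,g\in\Cs(\Omega)$ with
\[
|(R_\Omega(\lambda_j\tau_j^{-2})f,g)|>n\|f\|_p\|g\|_{p'} .
\]
For fixed $p$, each $j$ serves only finitely many $n$. Thus $j\to\infty$ as $n\to\infty$, which proves (2) for $p$. Since $R_\Omega(\lambda)$ is self-adjoint, it also proves (2) for $p'$. Finally, a $C_0$-semigroup on $L^p_\sigma(\Omega)$ agreeing with the Stokes semigroup on $\Cs(\Omega)$ would make the $\limsup$ in (2) finite, by the Laplace transform.
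\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} G.~Acosta, R.~G. Dur\'an and M.~A. Muschietti, \emph{Solutions of the divergence operator on John domains}, Adv. Math. \textbf{206} (2006), 373--401.

\bibitem{AC} P.~Auscher and T.~Coulhon, \emph{Riesz transform on manifolds and Poincar\'e inequalities}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{4} (2005), 531--555.

\bibitem{AL} M.~Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987), 803--847.

\bibitem{Boj} B.~Bojarski, \emph{Remarks on Sobolev imbedding inequalities}, Complex Analysis, Joensuu 1987, Lecture Notes in Math. 1351, Springer, 1988, 52--68.

\bibitem{BGMST} M.~Bolkart, Y.~Giga, T.-H. Miura, T.~Suzuki and Y.~Tsutsui, \emph{On analyticity of the $L^p$-Stokes semigroup for some non-Helmholtz domains}, Math. Nachr. \textbf{290} (2017), 2524--2546.

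\bibitem{BG} D.~Breit and A.~Gaudin, \emph{Optimal regularity results for the Stokes--Dirichlet problem}, arXiv:2511.19091.

\bibitem{BW} S.-S. Byun and L.~Wang, \emph{The conormal derivative problem for elliptic equations with BMO coefficients on Reifenberg flat domains}, Proc. London Math. Soc. (3) \textbf{90} (2005), 245--272.

\bibitem{CP} L.~A. Caffarelli and I.~Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. \textbf{51} (1998), 1--21.

\bibitem{DRS} L.~Diening, M.~R\r{u}\v{z}i\v{c}ka and K.~Schumacher, \emph{A decomposition technique for John domains}, Ann. Acad. Sci. Fenn. Math. \textbf{35} (2010), 87--114.

\bibitem{GT} F.~Gabel and P.~Tolksdorf, \emph{The Stokes operator in two-dimensional bounded Lipschitz domains}, J. Differential Equations \textbf{340} (2022), 227--272.

\bibitem{GHHS} M.~Geissert, H.~Heck, M.~Hieber and O.~Sawada, \emph{Weak Neumann implies Stokes}, J. Reine Angew. Math. \textbf{669} (2012), 75--100.

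\bibitem{Geng} J.~Geng, \emph{$W^{1,p}$ estimates for elliptic problems with Neumann boundary conditions in Lipschitz domains}, Adv. Math. \textbf{229} (2012), 2427--2448.

\bibitem{GS1} J.~Geng and Z.~Shen, \emph{Resolvent estimates for the Stokes operator in bounded and exterior $C^1$ domains}, Math. Ann. \textbf{391} (2025).

\bibitem{GS2} J.~Geng and Z.~Shen, \emph{Resolvent estimates in $L^\infty$ for the Stokes operator in nonsmooth domains}, arXiv:2408.03844.

\bibitem{Gia} M.~Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem{GM} M.~Giaquinta and G.~Modica, \emph{Non linear systems of the type of the stationary Navier--Stokes system}, J. Reine Angew. Math. \textbf{330} (1982), 173--214.

\bibitem{Giga} Y.~Giga, \emph{Analyticity of the semigroup generated by the Stokes operator in $L_r$ spaces}, Math. Z. \textbf{178} (1981), 297--329.

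\bibitem{GSC} P.~Gyrya and L.~Saloff-Coste, \emph{Neumann and Dirichlet heat kernels in inner uniform domains}, Ast\'erisque \textbf{336} (2011).

\bibitem{Haardt} L.~Haardt, \emph{$\mathrm L^p$-extrapolation via non-local decay estimates: theory and applications to the generalized Stokes operator with rough coefficients}, arXiv:2609.10427.

\bibitem{HNVW} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach Spaces, Vol.~II}, Springer, 2017.

\bibitem{KW} P.~C. Kunstmann and L.~Weis, \emph{New criteria for the $H^\infty$-calculus and the Stokes operator on bounded Lipschitz domains}, J. Evol. Equ. \textbf{17} (2017), 387--409.

\bibitem{LMS} A.~Lemenant, E.~Milakis and L.~V. Spinolo, \emph{On the extension property of Reifenberg-flat domains}, Ann. Acad. Sci. Fenn. Math. \textbf{39} (2014), 51--71.

\bibitem{Liang} S.~Liang, \emph{Maximal regularity for the Stokes operator in bounded $C^1$ domains}, arXiv:2611.04464.

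\bibitem{MK} V.~A. Marchenko and E.~Ya. Khruslov, \emph{Homogenization of Partial Differential Equations}, Birkh\"auser, 2006.

\bibitem{Murat} F.~Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{5} (1978), 489--507.

\bibitem{Shen05} Z.~Shen, \emph{Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators}, Ann. Inst. Fourier \textbf{55} (2005), 173--197.

\bibitem{Shen12} Z.~Shen, \emph{Resolvent estimates in $L^p$ for the Stokes operator in Lipschitz domains}, Arch. Ration. Mech. Anal. \textbf{205} (2012), 395--424.

\bibitem{ShenBook} Z.~Shen, \emph{Periodic Homogenization of Elliptic Systems}, Birkh\"auser, 2018.

\bibitem{Shen26} Z.~Shen, \emph{Resolvent estimates for the Stokes operator in a three-dimensional Lipschitz domain}, arXiv:2609.02552.

\bibitem{Taylor} M.~E. Taylor, \emph{Incompressible fluid flows on rough domains}, Semigroups of Operators: Theory and Applications, Birkh\"auser, 2000, 320--334.

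\bibitem{Tolk} P.~Tolksdorf, \emph{A non-local approach to the generalized Stokes operator with bounded measurable coefficients}, arXiv:2011.13771.

\bibitem{Weis} L.~Weis, \emph{Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity}, Math. Ann. \textbf{319} (2001), 735--758.

\end{thebibliography}

\end{document}
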